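\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rc}{\mathbf{Rc}}
\newcommand{\Rm}{\mathbf{Rm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\MR}{\mathcal{M}_{Rc}(m)}
\newcommand{\eps}{\varepsilon}

\title{Rigidity of the first Betti number over singular limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Betti number, collapsing, Hausdorff dimension, Seifert fibration, Ricci limit space.}

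\begin{document}

\begin{abstract}
We extend the Huang--Wang rigidity theorem for the first Betti number to arbitrary limit spaces. Let closed $m$-manifolds with a lower Ricci curvature bound converge to a compact space of Hausdorff dimension $k$. We show that the first Betti number drops by at most $m-k$. In the equality case, the manifolds are Seifert torus bundles over the limit away from a closed set of finite $(k-2)$-dimensional measure. This is optimal: the exceptional set can always be removed if $k\le1$ or $m\le3$, and in all other dimensions it must sometimes have positive $(k-2)$-dimensional measure, even when the limit is a flat orbifold. The main tools are an equivariant stability theorem for the regular part of a non-collapsed limit, and a surgery that hides topology in a codimension two singularity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Bochner's theorem, a closed $m$-manifold of non-negative Ricci curvature has $b_1\le m$, and only flat tori attain the bound. Gromov conjectured, and Colding proved \cite{Co,CC1}, that the topological part of this rigidity survives when the Ricci curvature is almost non-negative. Huang and Wang \cite{HW} found a relative version. If $M^m$ has Ricci curvature bounded below and is Gromov--Hausdorff close to a manifold $N^k$ of bounded geometry, then $b_1(M)-b_1(N)\le m-k$, and equality makes $M$ a torus bundle over $N$. They asked what happens for a general collapsing limit \cite[\S7]{HW}.

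The inequality has since been extended to all limits by Zamora \cite{Za}, with $k$ the rectifiable dimension; see also \cite{SZ,HHWZ}. For the equality case, Rong \cite{Ro} gave a proof without Ricci flow, J.~Wang \cite{W24} proved a nilmanifold fibration theorem for RCD spaces, and Peng, B.~Wang and Z.~Wang \cite{PWW} showed that the torus bundle is principal and finitely covered by a product. In these results on the equality case the base is a smooth manifold. J.~Wang \cite{W26} has also constructed fibrations over singular limits, assuming that all local universal covers are almost Euclidean at all small scales.

Here we treat the equality case with no assumption on the limit. Let $\MR$, $m\ge2$, be the class of closed connected Riemannian $m$-manifolds with $\Rc\ge-(m-1)g$. Suppose that $M_i\in\MR$ converge to a compact metric space $X$ through Gromov--Hausdorff approximations $\iota_i:M_i\to X$. Throughout, $\dim$ is Hausdorff dimension, $k=\dim X$, and $b_1=\dim_{\R}H_1(\,\cdot\,;\R)$.

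When $k$ is an integer, we say that $\{M_i\}$ is \emph{Seifert fibered over} an open set $V\subset X$ if for all large $i$ there are an open set $U_i\subset M_i$, a smooth action of an $(m-k)$-torus $T_i$ on $U_i$, and a map $F_i:U_i\to V$, such that:
\begin{enumerate}
\item[(S1)] the isotropy groups are finite, and $F_i$ induces a homeomorphism $U_i/T_i\to V$;
\item[(S2)] each orbit map $T_i\to M_i$ is injective on $H_1(\,\cdot\,;\R)$;
\item[(S3)] $\sup_{U_i}d(F_i,\iota_i)\to0$, and for each compact $V'\subset V$ we have $\iota_i^{-1}(V')\subset U_i$ for large $i$.
\end{enumerate}
For $V=X$ this makes all of $M_i$ a Seifert torus bundle over $X$. We call $x\in X$ \emph{$\delta$-regular} if, for some $s\le\delta$, the pointed Gromov--Hausdorff distance from $B_s(x)$ to the $s$-ball of $\R^k$ is less than $\delta s$.

\begin{theorem}[Rigidity over an arbitrary limit]\label{thm:main}
There is $\delta_m>0$, depending only on $m$, with the following property. Let $M_i\in\MR$ converge to a compact metric space $X$ of Hausdorff dimension $k$.
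\begin{enumerate}
\item For all large $i$, either $b_1(M_i)-b_1(X)=m-k$ or $b_1(M_i)-b_1(X)\le m-k-1$.
\end{enumerate}
Suppose now that $b_1(M_i)-b_1(X)=m-k$ for all $i$.
\begin{enumerate}
\item[(2)] After passing to a subsequence, there is a closed set $S\subset X$ with $\cH^{k-2}(S)<\infty$, empty if $k\le1$, such that $\{M_i\}$ is Seifert fibered over every open $V\Subset X\setminus S$. No $\delta_m$-regular point lies in $S$, and the actions are free over such points.
\item[(3)] For all large $i$, the group $\pi_1(M_i)$ has a central subgroup $\Z^{m-k}$ which is a direct factor of a subgroup of finite index.
\end{enumerate}
\end{theorem}

The Hausdorff dimension is at least the rectifiable dimension, and for Ricci limit spaces it can be larger \cite{PW}. So Claim (1) sharpens Zamora's inequality, and Claims (2) and (3) cover its equality case.

\begin{corollary}\label{cor:global}
In the equality case, $\{M_i\}$ is Seifert fibered over all of $X$ under any one of the following conditions:
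\begin{enumerate}
\item $k\le1$;
\item $m\le3$;
\item $|\Rc_{M_i}|\le m-1$ and $k\le3$;
\item every point of $X$ is $\delta_m$-regular, in which case $M_i\to X$ is a principal torus bundle.
\end{enumerate}
For large $i$, a finite abelian cover of $M_i$ is then diffeomorphic to the product of $\T^{m-k}$ with a closed manifold.
\end{corollary}

Case (4) contains the theorem of Huang and Wang; see Remark~\ref{rmk:smooth}. One would like $S$ to be empty for every limit. Our second result shows that this fails in all dimensions not covered by Cases (1) and (2), and that the size of $S$ in Theorem~\ref{thm:main} is optimal. Let $O=\T^2/\Z_6$ be the flat $2$-sphere with cone angles $\pi$, $2\pi/3$ and $\pi/3$, and let $o\in O$ be the point of angle $\pi/3$.

\begin{theorem}[Sharpness]\label{thm:example}
For all integers $m\ge4$ and $2\le k\le m$ there are closed manifolds
\[
M_i\cong\big((\mathbb S^2\times\T^2)\,\#\,j_i\CP^2\big)\times\T^{m-4},\qquad j_i\to\infty,
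\]
with $\Rc\ge-i^{-1}g$, converging to the flat orbifold $X=O\times\T^{k-2}$, such that $b_1(M_i)-b_1(X)=m-k$. No subsequence is Seifert fibered over an open set that meets $\{o\}\times\T^{k-2}$.
\end{theorem}

Thus \emph{a maximal drop of $b_1$ forces a Seifert fibration over every limit if and only if $k\le1$ or $m\le3$.}

To prove Theorem~\ref{thm:main}, we show that in the equality case suitable finite covers of the $M_i$ do not collapse, and that their deck groups converge to a finite extension of an $(m-k)$-torus. The limit action is then transplanted by the next theorem, in which $\Theta$ is the volume density.

\begin{theorem}[Equivariant stability]\label{thm:stab}
There is $\eps_m\in(0,\frac12)$ with the following property. Let $Z_i\in\MR$ converge without collapsing to a compact space $Z$, and let finite groups $A_i$ of isometries converge to $G$. Put $\cR=\{\Theta>1-\eps_m\}\subset Z$. After passing to a subsequence, for every $G$-invariant open $\Omega\Subset\cR$ and all large $i$ there are homomorphisms $\alpha_i:A_i\to G$, $A_i$-invariant open sets $\Omega_i\subset Z_i$, and $\alpha_i$-equivariant homeomorphisms $J_i:\Omega_i\to\Omega$, such that:
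\begin{enumerate}
\item the $G$-action transported to $\Omega_i$ by $J_i$ is smooth;
\item if $z_i\in\Omega_i$ converge to $z$ then $J_i(z_i)\to z$, and if $a_i\in A_i$ converge to $g$ then $\alpha_i(a_i)\to g$;
\item if $z_i\in Z_i$ converge to a point of $\Omega$, then $z_i\in\Omega_i$ for large $i$.
\end{enumerate}
\end{theorem}

Here $Z$ has no given smooth structure, it may be singular outside $\Omega$, and $G$ may have fixed points. Related equivariant results for smooth or everywhere almost Euclidean limits appear in \cite{Hu,ZZ,HHWZ,W26}.

We collect background in \S2. In \S3 we prove Claim (1) and construct the finite covers. Theorem~\ref{thm:stab} is proved in \S4, the equality case in \S5, and Theorem~\ref{thm:example} in \S6. Some remaining questions are listed in \S7.

\section{Background and preliminary discussion}

We use equivariant Gromov--Hausdorff convergence, its precompactness and its compatibility with quotients as in \cite{FY}. Convergent spaces are regarded as subsets of one metric space. Isometry groups of proper spaces act properly. For such a group $H$ and a base point $p$, put $H(R)=\{h\in H:d(hp,p)\le R\}$. The letter $C$ denotes constants that may change from line to line.

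\subsection{Non-collapsed limits}\label{ss:limits}
Let $Y$ be a pointed limit of complete $m$-manifolds with $\Rc\ge-(m-1)g$. By \cite{CC1}, either $\dim Y\le m-1$, or $Y$ is non-collapsed. In the latter case $\dim Y=m$, the volumes converge to $\cH^m$, and the density
\[
\Theta(y)=\lim_{s\to0}\frac{\cH^m(B_s(y))}{\omega_ms^m}\le1
\]
is lower semicontinuous. Moreover, the isometry group is a Lie group, and for small $\eps$ the set $\{\Theta>1-\eps\}$ is a connected topological $m$-manifold \cite{CC1,CC2}. Its complement has locally finite $\cH^{m-2}$ measure \cite{CJN}. Under a two-sided Ricci bound, the complement has dimension at most $m-4$ \cite{CN}.

Let $K$ be a finite group of isometries of a non-collapsed $Y$. The quotient $Y/K$ with the push-forward measure is an $\mathrm{RCD}(-(m-1),m)$ space \cite{GKMS}. The fixed set of a non-trivial isometry is null \cite{GS}, so this measure is $|K|\cH^m$. Thus $Y/K$ is a non-collapsed RCD space, and
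\begin{equation}\label{eq:density}
\Theta_{Y/K}([y])=\Theta_Y(y)/|K_y|.
\end{equation}
Volume convergence holds for non-collapsed RCD spaces, and their points of density less than $1$ form a set of dimension at most $m-1$ \cite{DG}. In particular,
\begin{equation}\label{eq:fix}
\dim\operatorname{Fix}(K)\le m-1\quad\text{if }K\ne1.
\end{equation}

\subsection{Slicing}
Let $\pi:Z\to X$ be a Lipschitz map of compact metric spaces, $B\subset Z$, and $a,s\ge0$. Eilenberg's inequality \cite[2.10.25]{Fe} states that
\begin{equation}\label{eq:eil}
\int_X^*\cH^a\big(B\cap\pi^{-1}(x)\big)\,d\cH^s(x)\le C\,\cH^{a+s}(B).
\end{equation}
Hence, if all fibers over a non-empty $V\subset X$ have positive $\cH^a$ measure, then $\dim V+a\le\dim\pi^{-1}(V)$. We also recall that a space of topological dimension $a$ has positive $\cH^a$ measure.

\subsection{The canonical Reifenberg theorem}
A harmonic Gromov--Hausdorff approximation to a Euclidean ball is an almost splitting map on a smaller ball. Therefore \cite[Theorem 7.10]{CJN} and its proof give the following; see also \cite[\S2.3]{HHWZ}.

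\begin{theorem}\label{thm:reif}
There is $\delta=\delta(n)>0$ with the following property. Let $B_4(p)$ be a ball in a complete $n$-manifold with $\Rc\ge-\delta g$, and let $h$ be a harmonic map on $B_4(p)$ which is a $\delta$-Gromov--Hausdorff approximation to a ball of radius $4$ in $\R^n$. Then $dh$ is invertible on $B_1(p)$, and $|h(x)-h(y)|\ge\frac14d(x,y)^2$ for $x,y\in B_1(p)$.
\end{theorem}

\section{The first Betti number and the Hausdorff dimension}

The idea of comparing $b_1(M_i)$ with the rank of a limit group, and of using a lattice in that group to build finite covers, appears in Huang--Huang--Wang--Zhu \cite{HHWZ}. We give a short direct version and combine it with slicing.

\begin{lemma}\label{lem:lattice}
Let $(Y_i,p_i,H_i)\to(Y,p,H)$, where the spaces are proper and the $H_i$ are closed abelian groups. Suppose that $g_1,\dots,g_b\in H$ generate a group $L$ with $H=L\cdot H(R_0)$. Choose $g_{j,i}\in H_i$ converging to $g_j$, let $L_i$ be the group they generate, and write $g_i^w=\prod_jg_{j,i}^{w_j}$ for $w\in\Z^b$. For each $R>R_0$ there is a finite set $\mathcal W\subset\Z^b$ such that, for large $i$,
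\begin{equation}\label{eq:cover}
H_i(2R)\subset\bigcup_{w\in\mathcal W}g_i^w\,H_i(R).
\end{equation}
Consequently $\langle H_i(R)\rangle\subset L_i\cdot H_i(R)$.
\end{lemma}

\begin{proof}
The compact set $H(2R)$ is covered by finitely many of the open sets $g^w\{h:d(hp,p)<R\}$. Let $\mathcal W$ index them. A sequence $h_i\in H_i(2R)$ subconverges to an element of one of these sets, and then $g_i^{-w}h_i\in H_i(R)$ eventually. This proves \eqref{eq:cover}. The last assertion follows by induction on word length, since $H_i(R)H_i(R)\subset H_i(2R)$.
\end{proof}

\subsection{The inequality}\label{ss:ineq}
Let $\hat M_i\to M_i$ be the cover with deck group $\Gamma_i=H_1(M_i;\Z)$. After passing to a subsequence, $(\hat M_i,p_i,\Gamma_i)\to(Y,p,\Gamma)$ with $Y/\Gamma=X$, compatibly with $\iota_i$. The locally compact abelian group $\Gamma$ is compactly generated, because $Y$ is geodesic and $X$ is compact. Hence
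\[
\Gamma\cong\R^a\times\Z^c\times K\qquad\text{with $K$ compact}.
\]
The lattice $L=\Z^a\times\Z^c$ acts freely and properly discontinuously. So $Z=Y/L$ is compact and locally isometric to $Y$. The group $G=\Gamma/L=\T^a\times K$ acts effectively on $Z$, with quotient map $\pi:Z\to X$.

Let $\theta:\Gamma\to\R^a$ be the projection. Choose a compactly supported Lipschitz function $\chi\ge0$ on $Y$ which is positive somewhere on every orbit. The map
\[
y\longmapsto\int_\Gamma\theta(\gamma)\chi(\gamma^{-1}y)\,d\gamma\Big/\int_\Gamma\chi(\gamma^{-1}y)\,d\gamma
\]
is locally Lipschitz and $\theta$-equivariant. It descends to a Lipschitz map
\begin{equation}\label{eq:u}
u:Z\to\T^a,\qquad u((t,\kappa)z)=t+u(z)\quad\text{for }(t,\kappa)\in G.
\end{equation}
In particular, all isotropy groups of $G$ lie in $K$, and the $\cH^a$ measures of the fibers of $\pi$ have a uniform positive lower bound. By \eqref{eq:eil},
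\begin{equation}\label{eq:a}
a+k\le\dim Z\le m.
\end{equation}

Next, $Y/(\R^a\times K)$ is a path connected normal covering space of $X$ with deck group $\Z^c$. So $\pi_1(X)$ surjects onto $\Z^c$, and
\begin{equation}\label{eq:c}
c\le b_1(X).
\end{equation}
Finally, apply Lemma~\ref{lem:lattice} to a basis of $L$, with $R>3\sup_i\operatorname{diam}M_i$. The finite set $\Gamma_i(R)$ generates $\Gamma_i$, so $L_i$ has finite index in $\Gamma_i$. Therefore, for large $i$,
\begin{equation}\label{eq:b}
b_1(M_i)\le a+c.
\end{equation}
Together these give $b_1(M_i)-b_1(X)\le a\le m-k$.

\subsection{Non-collapsed finite covers}

\begin{proposition}\label{prop:covers}
Suppose that $b_1(M_i)-b_1(X)>m-k-1$ for all $i$. Then $K$ is finite, and $b_1(M_i)-b_1(X)=a=m-k$ for large $i$. Moreover, with $Z_i=\hat M_i/L_i$ and $A_i=\Gamma_i/L_i$, the pairs $(Z_i,A_i)$ converge to $(Z,G)$ without collapsing.
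\end{proposition}

\begin{proof}
By \eqref{eq:a}--\eqref{eq:b},
\[
m-k-1<b_1(M_i)-b_1(X)\le a+c-b_1(X)\le a\le m-k.
\]
The three integers in the middle must coincide. So $b_1(M_i)=a+c=:b$ and $b_1(M_i)-b_1(X)=a$. Also $\dim Y=\dim Z\ge a+k>m-1$, so $Y$ is non-collapsed.

We show that $L_i\to L$. Since $L_i$ has finite index, there is a homomorphism $\theta_i:\Gamma_i\to\R^b$ with $\theta_i(g_i^w)=w$. Fix any large $R$, and let $\gamma$ maximize $|\theta_i|$ on $\Gamma_i(R)$. By \eqref{eq:cover}, $\gamma^2=g_i^w\gamma'$ with $w\in\mathcal W$ and $\gamma'\in\Gamma_i(R)$. Hence $2|\theta_i(\gamma)|\le|w|+|\theta_i(\gamma)|$, and $|\theta_i|$ is bounded on $\Gamma_i(R)$ independently of $i$. So a sequence $g_i^{w_i}$ of bounded displacement has bounded exponents, and its limit points lie in $L$. Thus $L_i\to L$ and $(Z_i,A_i)\to(Z,G)$. In particular $Z$ is a non-collapsed limit and $K$ is a Lie group.

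Suppose that $K$ contains a circle, with fixed set $B\subset Z$. This set is $G$-invariant. It has dimension at most $m-1$, by \eqref{eq:fix} applied to a finite subgroup of the circle. So $\dim\pi(B)\le m-1-a$ if $B\ne\emptyset$. Each fiber of $\pi$ outside $B$ contains an $(a+1)$-torus, so $\dim\pi(Z\setminus B)\le m-a-1$. This contradicts $a>m-k-1$. Hence $K$ is finite.

By \eqref{eq:u}, $Z$ is homeomorphic to $\T^a\times(Z/\T^a)$. Since $Z$ has topological dimension at least $m$, we get $\dim(Z/\T^a)\ge m-a$. Dividing by the finite isometry group $K$ does not change Hausdorff dimension, so $k\ge m-a$. With \eqref{eq:a} this gives $a=m-k$.
\end{proof}

Applying the proposition to a subsequence of counterexamples proves Claim (1) of Theorem~\ref{thm:main}.

\subsection{Regular points}

\begin{lemma}\label{lem:regular}
For each $\eps\in(0,\frac12)$ there is $\delta=\delta(m,\eps)>0$ such that the following holds in the setting of Proposition~\ref{prop:covers}. If $\pi(z)$ is $\delta$-regular, then $\Theta(z)>1-\eps$ and $G_z$ is trivial.
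\end{lemma}

\begin{proof}
The group $\R^{m-k}\times\Z^c$ acts freely and properly on $Y/K$ with quotient $X$. If $y\in Y$ lies over $z$, then $G_z\cong K_y$. By \eqref{eq:density}, it suffices to prove $\Theta_{Y/K}([y])>1-\eps$.

Suppose that this fails for a sequence $\delta_j\to0$, with $k$ fixed. Rescaling the spaces $Y/K$, we obtain non-collapsed $\mathrm{RCD}(-\delta_j',m)$ spaces $(\bar Y_j,y_j)$, where $\delta_j'\to0$ and $\Theta(y_j)\le1-\eps$. They carry closed isometry groups $H_j\cong\R^{m-k}\times\Z^{c_j}$ with $\bar Y_j/H_j\to\R^k$. Pass to a limit $(\bar Y,H)$, renormalizing the measures. The lines of $\R^k$ lift to $\bar Y$. By the splitting theorem \cite{Gi}, $\bar Y=\R^k\times Y'$, and the orbits of $H$ are the slices $\{x\}\times Y'$; compare \cite{Za}. As $Y'$ is homogeneous, it splits further as the product of $\R^n$ and a compact space. Here $k+n\le m$, and $\bar Y=\R^m$ if equality holds.

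The abelian group $H$ acts properly and transitively on $Y'$. It is therefore compactly generated and quasi-isometric to $\R^n$, so it has a cocompact subgroup $\Z^n$. The connected subgroup $\R^{m-k}\subset H_j$ lies in $\langle H_j(R)\rangle$ for every $R>0$. By Lemma~\ref{lem:lattice}, for large $j$ it stays within bounded distance of the span of $n$ vectors in $\R^{m-k}\times\R^{c_j}$. Hence $n\ge m-k$, and $\bar Y=\R^m$. Volume convergence and the Bishop--Gromov inequality now give $\Theta(y_j)\to1$, a contradiction.
\end{proof}

\section{Equivariant stability on the regular part}

In this section we prove Theorem~\ref{thm:stab}. We map the spaces to a representation of $G$ by eigenfunctions, as in \cite{BBG,HP,ZZ}, and project the images to one invariant smooth submanifold. Write $\eps=\eps_m$. The symbol $\Psi$ denotes positive quantities that depend only on $\eps$ and $m$ and tend to $0$ with $\eps$.

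\subsection{The eigenfunction maps}
Let $\phi_{j,i}$ be an orthonormal basis of eigenfunctions on $Z_i$, with eigenvalues $\lambda_{j,i}$ in increasing order. By \cite{CC3} we may pass to a subsequence along which, for each $j$, $\lambda_{j,i}\to\lambda_j$ and $\phi_{j,i}\to\phi_j$ uniformly, where $\{\phi_j\}$ is such a basis on $Z$. No further subsequence will be needed.

Fix $\Omega$. By compactness and volume comparison, we can multiply all metrics by one large constant so that $\Rc_{Z_i}\ge-\eps^4g$ and
\[
\cH^m(B_t(z))\ge(1-2\eps)\omega_mt^m\qquad(z\in N,\ t\le\eps^{-1}),
\]
where $N$ is the closed $\eps^{-1}$-neighborhood of $\Omega$. At all scales $\le1$, the space $(Z,z)$ is then $\Psi$-close to $\R^m$ in the pointed measured sense, for each $z\in N$ \cite{CC1}. The continuity of heat kernels \cite{AHT} and their Gaussian upper bound give
\begin{equation}\label{eq:heat}
\big|p_t(x,y)-(4\pi t)^{-m/2}e^{-d(x,y)^2/4t}\big|\le\Psi\qquad(x,y\in N,\ t=1,2).
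\end{equation}

Choose a large $n$ with $\lambda_n<\lambda_{n+1}$, and put $E=\R^{n+1}$. Define $\Phi:Z\times\R\to E$ by
\[
\Phi(x,\tau)=2(8\pi)^{m/4}\Big(e^{-\lambda_j}\cosh\big(\tau\sqrt{\lambda_j}\big)\phi_j(x)\Big)_{0\le j\le n},\qquad\Phi(x)=\Phi(x,0).
\]
Define $\Phi_i$ in the same way. Each $\Phi_i$ is harmonic on $Z_i\times\R$, and $\Phi_i\to\Phi$ uniformly for bounded $\tau$.

The maps are equivariant for the natural orthogonal representations $\rho_i$ of $A_i$ and $\rho$ of $G$ on $E$, and $\rho_i(a_i)\to\rho(g)$ whenever $a_i\to g$. Eigenfunctions separate points, and a decreasing chain of compact Lie groups stabilizes. So $\rho$ is faithful for large $n$, and we identify $G$ with $\rho(G)$. A theorem of Montgomery and Zippin \cite{MZ} says that a compact subgroup of a Lie group lying close enough to a given compact subgroup is conjugate into it by an element near the identity. Hence there are orthogonal matrices $O_i\to I$ with $\alpha_i:=O_i\rho_iO_i^{-1}$ taking values in $G$. We replace $\Phi_i$ by $O_i\Phi_i$, which is $\alpha_i$-equivariant.

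Recall that $p_t(x,y)=\sum_je^{-t\lambda_j}\phi_j(x)\phi_j(y)$ uniformly, and note that $e^{-\lambda}(\cosh(\tau\sqrt\lambda)-1)\le C\tau^2e^{-\lambda/2}$ for $|\tau|\le1$. For large $n$, \eqref{eq:heat} thus gives a quantity $s=\Psi$ such that, for $x,y\in N$ and $|\tau|\le1$,
\[
\Big||\Phi(x)-\Phi(y)|^2-8\big(1-e^{-d(x,y)^2/8}\big)\Big|\le s^4,\qquad|\Phi(x,\tau)-\Phi(x)|\le C(m)\tau^2.
\]
Now multiply all distances, the variable $\tau$ and the maps $\Phi,\Phi_i$ by $s^{-1}$. In the new scale, for $x,y\in N$,
\begin{align}
\big||\Phi(x)-\Phi(y)|-d(x,y)\big|&\le\Psi\quad\text{if }\min\{d(x,y),|\Phi(x)-\Phi(y)|\}\le10^3,\label{eq:iso}\\
|\Phi(x,\tau)-\Phi(x)|&\le\Psi\quad\text{if }|\tau|\le10.\label{eq:tau}
\end{align}
Let $N_t$ be the closed $t$-neighborhood of $\Omega$ in $Z$, in this scale. For large $i$ the same estimates hold for $\Phi_i$ at the points of $Z_i$ near $N_{500}$.

\subsection{An invariant smooth submanifold}
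The following is an equivariant form of a standard step in Reifenberg constructions; compare \cite{Na}. All constants are independent of $\dim E$, and linear maps are measured in the operator norm.

Let $z\in N_{20}$. Since $B_{200}(z)$ is $\Psi$-close to a Euclidean ball, \eqref{eq:iso} gives an affine $m$-plane $\Pi_z\ni\Phi(z)$ which is $\Psi$-Hausdorff close to $\Phi(N)$ inside $B_{100}(\Phi(z))$. Let $P_z$ be the orthogonal projection to the normal space of $\Pi_z$, and put $v_z(y)=P_z(y-\Phi(z))$. If $|\Phi(z)-\Phi(z')|\le50$, then $\Pi_z$ and $\Pi_{z'}$ are $\Psi$-close near $\Phi(z)$. Likewise $g\Pi_z$ and $\Pi_{gz}$ are $\Psi$-close for $g\in G$.

Let $\mathcal O\subset E$ be the open $10$-neighborhood of $\Phi(N_{20})$, and let $\{z_l\}$ be a maximal $1$-separated subset of $N_{20}$. Take a partition of unity $\chi_l$ on $\mathcal O$, supported in the balls $B_{13}(\Phi(z_l))$, whose multiplicity and $C^2$ norms are at most $C(m)$. With normalized Haar measure, put
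\[
P(y)=\int_G\sum_l\chi_l(gy)\,g^{-1}P_{z_l}\,g\;dg,\qquad v(y)=\int_G\sum_l\chi_l(gy)\,g^{-1}v_{z_l}(gy)\;dg.
\]
These maps are $G$-equivariant. On $B_{10}(\Phi(z))$ they are $\Psi$-close in $C^2$ to $P_z$ and $v_z$. Let $Q(y)$ be the spectral projection of the symmetric matrix $P(y)$ for the eigenvalues near $1$. It is equivariant, and by the resolvent formula it is also $\Psi$-close in $C^2$ to $P_z$. Define the $G$-invariant set
\[
W=\{y\in\mathcal O:Q(y)v(y)=0\}.
\]
On $B_{10}(\Phi(z))$ the map $P_z$ is injective on the image of $Q$. So there $W$ is the zero set of $P_zQv$, which is $\Psi$-close in $C^2$ to $v_z$. By the implicit function theorem, inside $B_9(\Phi(z))$ the set $W$ is the graph over $\Pi_z$ of a smooth map of $C^2$ norm at most $\Psi$.

Consequently the nearest point projection $\operatorname{pr}$ to $W$ is smooth and $G$-equivariant on the $1$-neighborhood of $\Phi(N_{20})$. If $\operatorname{pr}(y)=w$, then $y-w\perp T_wW$ and $\ker d\operatorname{pr}_y=(T_wW)^\perp$.

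\subsection{Proof of Theorem~\ref{thm:stab}}
Let $D_i\subset Z_i$ be the $A_i$-saturation of the set of points at distance less than $10$ from $\Omega$. For large $i$ it lies within distance $11$ of $\Omega$. Define equivariant maps
\[
f=\operatorname{pr}\circ\Phi:N_{15}\to W,\qquad f_i=\operatorname{pr}\circ\Phi_i:D_i\to W.
\]
They differ from $\Phi$ and $\Phi_i$ by at most $\Psi$, and $f_i\to f$ uniformly.

Let $x\in Z_i$ lie within distance $16$ of $\Omega$, and let $w\in W$ satisfy $|w-\Phi_i(x)|\le1$. Let $\ell:E\to T_wW$ be the orthogonal projection. The map
\[
(x',\tau)\longmapsto\big(\ell\,\Phi_i(x',\tau),\tau\big)
\]
is harmonic on $B_4((x,0))\subset Z_i\times\R$. By \eqref{eq:iso} and \eqref{eq:tau}, it is a $\Psi$-approximation to a ball in $\R^{m+1}$. For small $\eps$, Theorem~\ref{thm:reif} shows that $d(\ell\Phi_i)_x$ is invertible and that
\begin{equation}\label{eq:holder}
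|\ell\Phi_i(x')-\ell\Phi_i(x)|\ge\tfrac14d(x,x')^2\qquad(x'\in B_1(x)).
\end{equation}
This estimate passes to $\Phi$ in the limit.

Take $x\in D_i$ and $w=f_i(x)$. The invertibility of $d(\ell\Phi_i)_x$ shows that $df_i$ is invertible at $x$. If $f_i(x')=w$, then $d(x,x')\le\Psi$ by \eqref{eq:iso}, and $\ell\Phi_i(x')=\ell w=\ell\Phi_i(x)$. So $x'=x$ by \eqref{eq:holder}. Thus $f_i$ is a diffeomorphism onto an open subset of $W$. The same argument shows that $f$ is injective. By invariance of domain, $f$ maps $\Omega$ homeomorphically onto an open subset of $W$.

We check that $f(\Omega)\subset f_i(D_i)$ for large $i$. Let $z\in\Omega$, and pick $z_i\in Z_i$ close to $z$. The set $W\cap B_1(\Phi(z))$ is connected, contains $f(z)$ and $f_i(z_i)$, and misses $f_i(\partial B_2(z_i))$. So it lies in $f_i(B_2(z_i))$.

Now put $\Omega_i=f_i^{-1}(f(\Omega))$ and $J_i=f^{-1}\circ f_i$. Property (1) holds because $G$ acts smoothly on $W$. Property (2) follows from $f_i\to f$, the injectivity of $f$ on the compact set $N_{15}$, and $O_i\to I$. Property (3) holds because $f(\Omega)$ is open in $W$.\qed

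\section{The rigidity case}

Assume that $b_1(M_i)-b_1(X)=m-k=:r$ for all $i$. We pass to a subsequence for which Proposition~\ref{prop:covers} and Theorem~\ref{thm:stab} apply. So $M_i=Z_i/A_i$ with $A_i$ acting freely, and $G=\T^r\times K$ with $K$ finite. Let $\delta_m=\delta(m,\eps_m)$ be given by Lemma~\ref{lem:regular}.

\subsection{The torus actions}\label{ss:actions}
We prove Claim (2) of Theorem~\ref{thm:main}. The set $Z\setminus\cR$ is compact and $G$-invariant. Put
\[
S=\pi(Z\setminus\cR).
\]
The $\cH^r$ measures of the fibers of $\pi$ have a positive lower bound, and $\cH^{m-2}(Z\setminus\cR)<\infty$. If $k\le1$, then $r>m-2$, so $Z\setminus\cR$ contains no fiber and $S=\emptyset$. If $k\ge2$, then \eqref{eq:eil} gives $\cH^{k-2}(S)<\infty$. By Lemma~\ref{lem:regular}, $S$ contains no $\delta_m$-regular point.

Given $V\Subset X\setminus S$, apply Theorem~\ref{thm:stab} to $\Omega=\pi^{-1}(V)$. Put
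\[
U_i=\Omega_i/A_i\subset M_i,\qquad T_i=G/\alpha_i(A_i),
\]
and let $F_i$ be induced by $\pi\circ J_i$. For large $i$ the finite group $\alpha_i(A_i)$ meets every component of $G$. So $T_i$ is an $r$-torus, finitely covered by $\T^r$. It acts smoothly on $U_i\cong\Omega/\alpha_i(A_i)$ with quotient $\Omega/G=V$. Its isotropy groups are images of the groups $G_z\subset K$. They are finite, and trivial over $\delta_m$-regular points. This proves (S1). Properties (2) and (3) of Theorem~\ref{thm:stab} give (S3).

For (S2), choose continuous maps $u_i:Z_i\to\T^r$ converging uniformly to the map $u$ of \eqref{eq:u}. For large $i$ and all $a\in A_i$, the map $u_i\circ a$ is uniformly close to a translate of $u_i$, hence homotopic to $u_i$. So the classes in $u_i^*H^1(\T^r;\R)$ are $A_i$-invariant, and therefore are pulled back from $M_i$. On each $\T^r$-orbit in $\Omega_i$, the map $u_i$ is homotopic to $u\circ J_i$, which is a homeomorphism of the orbit onto $\T^r$. Hence $H^1(M_i;\R)\to H^1(T_i;\R)$ is onto for each orbit map.

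\subsection{The fundamental group}
We prove Claim (3). It is enough to do so along our subsequence. We first show that, for a suitable connected $\Omega$, the map $\pi_1(\Omega_i)\to\pi_1(Z_i)$ is onto for large $i$.

Fix a ball $B_{3s}(z)\Subset\cR$, and let $\eta>0$. Since $\cH^{m-1}(Z\setminus\cR)=0$, we can cover $Z\setminus\cR$ by finitely many balls $B_{s_j}(z_j)$ centered in it, with $3s_j<s$ and $\sum s_j^{m-1}<\eta$. Since $\cR$ is connected, there is a connected $G$-invariant open $\Omega\Subset\cR$ containing the complement of these balls. Let $z_i\to z$ and $z_{j,i}\to z_j$. Let $\chi_i$ be the minimum over $j$ of radial cut-off functions that vanish on $B_{2s_j}(z_{j,i})$ and equal $1$ outside $B_{3s_j}(z_{j,i})$. For large $i$, the function $\chi_i$ has compact support in $\Omega_i$ and equals $1$ on $B_s(z_i)$. By volume comparison, $\int|\nabla\chi_i|\le C\eta$.

Suppose that the cover $Z_i'\to Z_i$ defined by the image of $\pi_1(\Omega_i)$ is non-trivial. The set $\Omega_i$ lifts homeomorphically to a component of its preimage. Lift $\chi_i$ to this component and extend it by zero, obtaining $\chi'$. Let $z'$ be the lift of $z_i$ in this component. The group $\pi_1(Z_i,z_i)$ is generated by loops of length at most $3D$, where $D=\sup_i\operatorname{diam}Z_i$. So there is another lift $z''$ with $d(z',z'')\le3D$. Now $\chi'=1$ on $B_s(z')$ and $\chi'=0$ on $B_s(z'')$, and both balls have volume at least $|B_s(z_i)|$. Buser's $L^1$ Poincar\'e inequality \cite{Bu} on $B_{3D+s}(z')$ gives
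\[
|B_s(z_i)|\le C\int|\nabla\chi'|\le C\eta,
\]
with $C$ independent of $i$ and $\eta$. For small $\eta$ this contradicts non-collapsing.

It follows that $\pi_1(U_i)\to\pi_1(M_i)$ is onto. The image of $\pi_1(T_i)$ under an orbit map is central in $\pi_1(U_i)$, so its image $\Lambda$ in $\pi_1(M_i)$ is central. By (S2), $\Lambda\cong\Z^r$, and some homomorphism $\pi_1(M_i)\to\Z^r$ is injective on $\Lambda$. The direct product of $\Lambda$ with the kernel of this homomorphism has finite index. The proof of Theorem~\ref{thm:main} is complete.\qed

\subsection{Proof of Corollary~\ref{cor:global}}
It suffices to show that every subsequence has a further subsequence with the stated properties. In Cases (1) and (4), $S=\emptyset$ by Theorem~\ref{thm:main}. In Case (3), $\dim(Z\setminus\cR)\le m-4<r$, so again $Z\setminus\cR$ contains no fiber.

In Case (2) we use Simon's theorem \cite[Theorem 1.9]{Si}. As $m\le3$ and the $Z_i$ are non-collapsed, their Ricci flows $g_i(t)$ exist on a common interval $[0,T]$. Their volumes are bounded below, and
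\[
|\Rm_{g_i(t)}|\le C/t,\qquad d_{g_i(0)}-C\sqrt t\le d_{g_i(t)}\le Cd_{g_i(0)}.
\]
The flows are $A_i$-invariant by uniqueness. Along a subsequence, for each $t=T/j$ with $j\in\mathbb N$, the distances $d_{g_i(t)}$ converge to a continuous $G$-invariant pseudometric $d_t$ on $Z$. The curvature bound gives $d-C\sqrt t\le d_t\le C(t)d_T$. Hence $d_T$ is a metric, and by compactness it defines the topology of $Z$. So $(Z_i,g_i(T),A_i)\to(Z,d_T,G)$ with bounded curvature and without collapsing, and this limit has density $1$ everywhere. After a constant rescaling, Theorem~\ref{thm:stab} applies to it with $\Omega=Z$. The construction of \S\ref{ss:actions} then gives the fibration over $X$.

In all cases $\Omega_i=Z_i$ carries a smooth free $\T^r$-action with the equivariant map $u\circ J_i$ to $\T^r$. So the smooth principal bundle $Z_i\to Z_i/\T^r$ is trivial.\qed

\begin{remark}\label{rmk:smooth}
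If $X$ is a smooth closed manifold with a continuous Riemannian metric, then $M_i/T_i$ can be taken diffeomorphic to $X$. Indeed, Lemma~\ref{lem:regular} shows that $\Theta\equiv1$ and $G$ acts freely, so \S4 applies with $\Omega=Z$, with arbitrarily small $\eps$, and at arbitrarily small scales. Embed $X$ smoothly in a Euclidean space, and consider $q=\pi\circ f^{-1}:W\to X$. A submetry $\R^m\to\R^k$ is an orthogonal projection up to isometry. So in each graph chart of $W$, the map $q$ is uniformly close to an affine map onto a tangent plane of $X$, whose non-zero singular values have bounds depending only on the embedding. Mollify $q$ over $W$ with a normalized kernel $\chi(|w-w'|)$, and project back to $X$. The result is a $G$-invariant submersion close to $q$. It induces a local diffeomorphism $W/G\to X$ homotopic to a homeomorphism, hence a diffeomorphism. By Cheeger--Gromov compactness, this recovers \cite[Theorem 1.1]{HW}.
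\end{remark}

\section{Topology hidden in a codimension two singularity}

We now prove Theorem~\ref{thm:example}. Inserting copies of $\CP^2$ under a lower Ricci bound goes back to Perelman \cite{Pe}. We also use the slowly varying cones of Colding and Naber \cite{CoN}, and the observation of Hupp, Naber and Wang \cite{HNW} that a cone point can be created at a small cost in Ricci curvature. We need the surgery to have compact support in the product of $\R^2$ with a smoothed flat cone, and to lose arbitrarily little Ricci curvature. All the computations are given below.

\subsection{A cap with a conical end}
Let $h_{a,b}=a^2\sigma_3^2+b^2(\sigma_1^2+\sigma_2^2)$ be the Berger metrics on $\mathbb S^3$, where $h_{1,1}$ is the unit sphere and $\sigma_3$ is dual to the Hopf field. The volume of $h_{a,b}$ is $2\pi^2ab^2$. Its Ricci eigenvalues are $2a^2b^{-4}$ and $4b^{-2}-2a^2b^{-4}$, and both exceed $2$ if $b^2<a\le b<1$. Our cap is a deformation of the Eguchi--Hanson metric; compare \cite{Zh}.

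\begin{lemma}\label{lem:cap}
There are $a_*,b_*$ with $b_*^2<a_*<b_*<0.7$ and $a_*b_*^2>0.19$, and a complete metric with $\Rc\ge0$ on $\CP^2\setminus\{pt\}$, whose end is isometric to the end of the cone over $h_{a_*,b_*}$.
\end{lemma}

\begin{proof}
The Ricci tensor of $dt^2+h_{a(t),b(t)}$ is diagonal, with eigenvalues
\[
R_0=-\frac{a''}a-\frac{2b''}b,\qquad R_3=-\frac{a''}a-\frac{2a'b'}{ab}+\frac{2a^2}{b^4},\qquad R_1=-\frac{b''}b-\frac{a'b'}{ab}-\frac{b'^2}{b^2}+\frac4{b^2}-\frac{2a^2}{b^4}.
\]
They vanish for the Eguchi--Hanson functions $(a_0,b_0)$, given by $b_0''=2b_0^{-5}$, $b_0(0)=1$, $b_0'(0)=0$ and $a_0=b_0b_0'$. Here $a_0/b_0=(1-b_0^{-4})^{1/2}$ and $a_0'(0)=2$. Take $a=a_0/2$ and $b=\sqrt{2/5}\,b_0$. Then $a'(0)=1$, so the metric extends smoothly over the zero section of the Hopf line bundle, whose total space is $\CP^2\setminus\{pt\}$. Moreover
\[
R_0=0,\qquad R_3=\frac{9a_0^2}{8b_0^4}\ge0,\qquad R_1=\frac6{b_0^2}-\frac{9a_0^2}{8b_0^4}>0.
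\]
The asymptotic cone is the cone over $h_{1/2,\sqrt{2/5}}$, and these parameters satisfy the required strict inequalities.

To make the end exactly conical, write $a=fe^{2\tau}$ and $b=fe^{-\tau}$. Then $R_0=-3f''/f-6\tau'^2$, and $\tau'=O(t^{-5})$, $\tau''=O(t^{-6})$. Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $\tilde\tau,\tilde f$ to agree with $\tau,f$ for $t\le R$ and to satisfy
\[
\tilde\tau'=\chi(t/R)\tau',\qquad\tilde f''=-2\tilde\tau'^2\tilde f.
\]
The new metric still has $R_0=0$, and it is an exact cone for $t\ge2R$. As $R\to\infty$, its cross-section tends to $h_{1/2,\sqrt{2/5}}$, and the rescaled region $R\le t\le2R$ converges in $C^2$ to a region of the asymptotic cone. That cone has $R_1,R_3>0$. So $\Rc\ge0$ everywhere for large $R$.
\end{proof}

\subsection{Changing the cross-section}
The next lemma is a variant of \cite[Lemma 2.1]{CoN}. We write $|h|$ for the volume of a metric $h$.

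\begin{lemma}\label{lem:cones}
Let $h_s$, $0\le s\le1$, be a smooth path of metrics on $\mathbb S^3$ with $\Rc_{h_s}>2h_s$, $|h_s|\ge|h_1|$ and $|h_0|>|h_1|$. Then $(0,\infty)\times\mathbb S^3$ has a metric with $\Rc\ge0$ which is the cone over $h_0$ near $0$, and whose other end is isometric to the end of the cone over $h_1$.
\end{lemma}

\begin{proof}
The metrics $\bar h_s=(|h_1|/|h_s|)^{2/3}h_s$ have constant volume and $\Rc\ge(2+c)\bar h_s$ for some $c>0$. Also $h_0=\kappa^2\bar h_0$ with $\kappa>1$. By Moser's theorem, after pulling back by an isotopy we may assume that their volume form is independent of $s$.

Let $\eps>0$ be small and $I=[1,e^{1/\eps}]$. Put $s(t)=\chi(\eps\log t)$, where $\chi:\R\to[0,1]$ is smooth, equals $0$ on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Choose a smooth concave $f$ with $f=\kappa t$ near $0$, with $f'=1$ for large $t$, and with
\[
f'(t)=1+\sqrt\eps\,(2-\eps\log t)\quad\text{on }I.
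\]
Consider $dt^2+f^2\bar h_{s(t)}$. Outside $I$ it is a warped product with concave warping function. It has $\Rc\ge0$ there, because $f'\le\kappa$ to the left of $I$ and $f'\le1+\sqrt\eps$ to the right.

On $I$ we have $t\le f\le\kappa t$ and $f''=-\eps^{3/2}/t$. The tensor $\dot h=\partial_t\bar h_{s(t)}$ is trace-free. With respect to $\bar h_{s(t)}$ it satisfies $|\dot h|+|\nabla\dot h|+t|\partial_t\dot h|\le C\eps/t$. For a unit vector $v$ tangent to the spheres, the Riccati, Codazzi and Gauss equations give
\begin{align*}
\Rc(\partial_t,\partial_t)&=-3f''/f-\tfrac14|\dot h|^2\ge(3\kappa^{-1}\eps^{3/2}-C\eps^2)t^{-2},\\
|\Rc(\partial_t,v)|&=\tfrac12|(\operatorname{div}\dot h)(v)|\le C\eps t^{-2},\\
\Rc(v,v)&\ge f^{-2}(2+c-2f'^2-ff'')-C\eps t^{-2}\ge\tfrac12c\kappa^{-2}t^{-2}.
\end{align*}
Since $\eps^2=o(\eps^{3/2})$, the Ricci tensor is positive on $I$ for small $\eps$.
\end{proof}

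\subsection{The local surgery}
For small $\eta>0$, choose a smooth concave function $\varphi$ on $[0,\infty)$ with $\varphi(x)=x$ near $0$, $\varphi'=\frac16$ on $[\eta,\infty)$, and $|x\varphi''|\le\eta/6$. This is possible because $\int_0^\eta dx/x=\infty$. Since $\varphi-x\varphi'=-\int_0^xy\varphi''(y)\,dy$, we have
\begin{equation}\label{eq:phi}
0\le\varphi-x\varphi'\le\eta\varphi,\qquad\varphi\le\min\{x,\ x/6+\eta\}.
\end{equation}
The surface $\Sigma_\eta=(\R^2,d\rho^2+\varphi(\rho)^2d\vartheta^2)$ has non-negative curvature. It is the flat cone of angle $\pi/3$, rounded off within distance $6\eta$ of the vertex. On $\R^2\times\Sigma_\eta$ use coordinates $(\xi,\rho,\vartheta)$, and put $t=(|\xi|^2+\rho^2)^{1/2}$. In the rest of this section $C$ is independent of $\eta$.

\begin{proposition}\label{prop:surgery}
For small $\eta$, the ball $\{t\le1\}\subset\R^2\times\Sigma_\eta$ can be replaced by a copy of $\CP^2$ minus a ball, of diameter at most $C$, so that the resulting smooth metric has $\Rc\ge-C\sqrt\eta\,g$.
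\end{proposition}

\begin{proof}
\emph{Step 1: creating a cone point.} Fix a smooth positive function $\psi(t)$ with $\psi=t$ for $t\le\frac12$ and $\psi=1$ for $t\ge\frac34$. On $\R^4\setminus\{0\}$ consider
\[
g=|d\xi|^2+d\rho^2+w^2d\vartheta^2,\qquad w=\psi\,\varphi(x),\qquad x=\rho/\psi.
\]
This metric is smooth, since $w=\rho$ near $\{\rho=0\}$. It agrees with the product metric for $t\ge\frac34$. It is a warped product over a flat half-space, so its Ricci tensor is $-\nabla^2w/w$ on the base and $-\Delta w/w$ on the circles. By \eqref{eq:phi} and concavity,
\[
\nabla^2w=(\varphi-x\varphi')\nabla^2\psi+\psi\varphi''\,dx\otimes dx\le C\eta t^{-2}w.
\]
Hence $\Rc_g\ge-C\eta t^{-2}g$. For $t\le\frac12$, the metric $g$ is the cone over
\[
h_1=g_++\varphi(y)^2d\vartheta^2,
\]
where $g_+$ is the unit $2$-hemisphere and $y=\rho/t$ is its height function. So $\Rc_{h_1}\ge(2-C\eta)h_1$.

The functions $\varphi_s(x)=(1-s)x+s\varphi(x)$ are concave, equal $x$ near $0$, and satisfy the first estimate in \eqref{eq:phi}. Therefore the metrics $h_s=g_++\varphi_s(y)^2d\vartheta^2$ also satisfy $\Rc_{h_s}\ge(2-C\eta)h_s$. The metric $h_0$ is the unit sphere, $|h_s|$ is decreasing in $s$, and
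\[
|h_1|\le2\pi^2\big(\tfrac16+2\eta\big)<0.19\cdot2\pi^2.
\]

\emph{Step 2: sharpening the cone.} Put $\lambda=1-\sqrt\eta$. For $t\le\frac12$ replace $g$ by $dt^2+f(t)^2h_1$, where $f=t$ near $\frac12$, $f'=\lambda$ for $t\le\frac14$, and $0\le f''\le C\sqrt\eta$. On $\{t\ge\frac14\}$ we then have $\Rc\ge-C\sqrt\eta\,g$. For $t\le\frac14$, down to the zero of $f$, the metric is the cone over $\lambda^2h_1$. For small $\eta$, every metric $\lambda^2h_s$ has all Ricci eigenvalues greater than $2$.

\emph{Step 3: inserting the cap.} Start from the metric $h_{a_*,b_*}$ of Lemma~\ref{lem:cap}. Increase $a$ to $b_*$, then increase the radius of this round sphere to $\lambda$, and then follow the path $\lambda^2h_s$. After reparametrization this is a smooth path satisfying the hypotheses of Lemma~\ref{lem:cones}. Attach a small rescaled copy of the cap of Lemma~\ref{lem:cap} to the inner end of the metric of Lemma~\ref{lem:cones}. We obtain a metric with $\Rc\ge0$ on $\CP^2\setminus\{pt\}$ whose end is that of the cone over $\lambda^2h_1$. A small rescaled copy of it replaces a neighborhood of the vertex from Step 2. The diameter bound follows, since every point of the new region is within distance $2$ of $\{t=1\}$.
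\end{proof}

\subsection{Proof of Theorem~\ref{thm:example}}
Let $\T_i^{m-2}=\T_i^2\times\T_i^{m-4}$ be a product of $k-2$ circles of length $1$ and $m-k$ circles of length $i^{-1}$, in any order. Put $\ell_i=i^{-3}$, and choose $\eta_i$ with $C\sqrt{\eta_i}\,\ell_i^{-2}\le i^{-1}$. Round off the three cone points of $O$ with non-negative curvature at scales tending to $0$, using $\Sigma_{\eta_i}$ scaled by $\ell_i$ at $o$. This gives spheres $O_i\to O$.

Take a square grid of mesh $i^{-2}$ in $\{o\}\times\T_i^2\subset O_i\times\T_i^2$, and let $j_i\ge i^2$ be its cardinality. At every grid point perform the surgery of Proposition~\ref{prop:surgery}, scaled by $\ell_i$. Let $M_i$ be the product of the resulting $4$-manifold with $\T_i^{m-4}$. It has the stated diffeomorphism type and $\Rc\ge-i^{-1}g$.

The modified regions have diameter $O(i^{-3})$ before and after surgery, and their mutual distances are at least $i^{-2}/2$. So the surgeries change distances by $O(i^{-1})$, and $M_i\to X=O\times\T^{k-2}$. Also $b_1(M_i)=m-2$ and $b_1(X)=k-2$.

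Suppose that a subsequence is Seifert fibered over an open set containing a point $x\in\{o\}\times\T^{k-2}$. As $X$ is a topological manifold, we may restrict to a contractible open neighborhood $V$ of $x$. A smooth torus action with finite isotropy groups and contractible quotient has the real cohomology of the torus, by the spectral sequence of the Borel construction. So $b_2(U_i)=\binom{m-k}2$.

On the other hand, by (S3) the set $U_i$ contains $\iota_i^{-1}(B)$ for a fixed ball $B$ about $x$. This set contains a growing number of spheres $\CP^1\times\{pt\}$ from distinct surgeries. These spheres are linearly independent in $H_2(M_i;\R)$, hence in $H_2(U_i;\R)$. So $b_2(U_i)\to\infty$, a contradiction.\qed

\section{Further discussions}

For $m=k=4$, the manifolds of Theorem~\ref{thm:example} have almost non-negative Ricci curvature, bounded diameter, volume bounded below, and $b_1=2$. Their Euler characteristic is $j_i>0$, so no finite cover fibers over a circle. They are non-collapsed counterparts of Anderson's examples \cite{An}. In particular, the lower sectional curvature bound in the fibration theorem of Huang--Huang--Wang--Zhu \cite{HHWZ} cannot be traded for a lower volume bound.

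Several questions remain open. The set $S$ in Theorem~\ref{thm:main} is constructed from a subsequence, and we have not shown that it can be chosen in terms of $X$ and $m$ alone. Cone angles close to $2\pi$ hide no topology, while the angle $\pi/3$ does, and we do not know the threshold. Finally, we have not decided whether $S$ can always be removed under a lower sectional curvature bound.

\begin{thebibliography}{HHWZ}
\bibitem[AHT]{AHT} L. Ambrosio, S. Honda and D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $\mathrm{RCD}^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).
\bibitem[An]{An} M. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992).
\bibitem[BBG]{BBG} P. B\'erard, G. Besson and S. Gallot, \emph{Embedding Riemannian manifolds by their heat kernel}, Geom. Funct. Anal. 4 (1994).
\bibitem[Bu]{Bu} P. Buser, \emph{A note on the isoperimetric constant}, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).
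\bibitem[CC1]{CC1} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).
\bibitem[CC2]{CC2} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. II}, J. Differential Geom. 54 (2000).
\bibitem[CC3]{CC3} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. 54 (2000).
\bibitem[CJN]{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem[CN]{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
\bibitem[Co]{Co} T. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).
\bibitem[CoN]{CoN} T. Colding and A. Naber, \emph{Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications}, Geom. Funct. Anal. 23 (2013).
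\bibitem[DG]{DG} G. De Philippis and N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem[Fe]{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.
\bibitem[FY]{FY} K. Fukaya and T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992).
\bibitem[GKMS]{GKMS} F. Galaz-Garc\'ia, M. Kell, A. Mondino and G. Sosa, \emph{On quotients of spaces with Ricci curvature bounded below}, J. Funct. Anal. 275 (2018).
\bibitem[Gi]{Gi} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.
\bibitem[GS]{GS} L. Guijarro and J. Santos-Rodr\'iguez, \emph{On the isometry group of $\mathrm{RCD}^*(K,N)$-spaces}, Manuscripta Math. 158 (2019).
\bibitem[HP]{HP} S. Honda and Y. Peng, \emph{A note on the topological stability theorem from RCD spaces to Riemannian manifolds}, Manuscripta Math. 172 (2023).
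\bibitem[Hu]{Hu} H. Huang, \emph{Fibrations, and stability for compact group actions on manifolds with local bounded Ricci covering geometry}, arXiv:2002.07383.
\bibitem[HHWZ]{HHWZ} H. Huang, X.-T. Huang, J. Wang and X. Zhu, \emph{Fibrations, the first Betti number, and almost nonnegative Ricci curvature}, arXiv:2605.24380.
\bibitem[HW]{HW} S. Huang and B. Wang, \emph{Rigidity of the first Betti number via Ricci flow smoothing}, arXiv:2004.09762.
\bibitem[HNW]{HNW} E. Hupp, A. Naber and K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, arXiv:2308.03909.
\bibitem[MZ]{MZ} D. Montgomery and L. Zippin, \emph{A theorem on Lie groups}, Bull. Amer. Math. Soc. 48 (1942).
\bibitem[Na]{Na} A. Naber, \emph{Lecture notes on rectifiable Reifenberg for measures}, arXiv:1812.07564.
\bibitem[PW]{PW} J. Pan and G. Wei, \emph{Examples of Ricci limit spaces with non-integer Hausdorff dimension}, Geom. Funct. Anal. 32 (2022).
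\bibitem[PWW]{PWW} X. Peng, B. Wang and Z. Wang, \emph{Structure of torus fibration under the first Betti number restriction}, arXiv:2605.11552.
\bibitem[Pe]{Pe} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. 30 (1997).
\bibitem[Ro]{Ro} X. Rong, \emph{Collapsed manifolds with local Ricci bounded covering geometry}, arXiv:2211.09998.
\bibitem[SZ]{SZ} J. Santos-Rodr\'iguez and S. Zamora, \emph{On fundamental groups of RCD spaces}, J. Reine Angew. Math. 799 (2023).
\bibitem[Si]{Si} M. Simon, \emph{Ricci flow of non-collapsed three manifolds whose Ricci curvature is bounded from below}, J. Reine Angew. Math. 662 (2012).
\bibitem[W24]{W24} J. Wang, \emph{Non-collapsed RCD spaces with local bounded covering geometry}, arXiv:2412.06131.
\bibitem[W26]{W26} J. Wang, \emph{Fibrations and nilpotent collapsing structure}, arXiv:2611.23726.
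\bibitem[Za]{Za} S. Zamora, \emph{First Betti number and collapse}, arXiv:2209.12628.
\bibitem[ZZ]{ZZ} S. Zamora and X. Zhu, \emph{Topological rigidity of small $\mathrm{RCD}(K,N)$ spaces with maximal rank}, arXiv:2406.10189.
\bibitem[Zh]{Zh} S. Zhou, \emph{A family of $4$-manifolds with nonnegative Ricci curvature and prescribed asymptotic cone}, arXiv:2406.02279.
\end{thebibliography}

\end{document}
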